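\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\per}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{The boundary layer on a plate in an oscillating stream}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prandtl's equations are studied on a plate with a sharp leading edge in a time-periodic stream. For every smooth positive stream there is a unique maximal time-periodic weak solution with positive shear. It covers the whole plate if the pressure gradient is favorable. In Lighthill's problem, where the stream is uniform in space, every oscillation forces it to end at a finite distance. For oscillations of small amplitude $\eps$, this distance is shown to be $c\,\eps^{-2}+O(\eps^{-1})$ with an explicit constant $c$. Up to that range, the classical description of the flow as a Blasius layer plus a Stokes layer is justified.
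\end{abstract}

\section{Introduction}

Let a viscous liquid stream along the plate $\{x>0,\ y=0\}$, and let its velocity $U(t,x)$ outside the boundary layer be prescribed. With the viscosity scaled to one, the tangential and normal velocities $u$ and $v$ in the layer obey Prandtl's equations
\begin{equation}\label{prandtl}
\left\{\begin{aligned}
&\partial_tu+u\,\partial_xu+v\,\partial_yu-\partial_y^2u=G:=\partial_tU+U\partial_xU &&\text{for } x,y>0,\\
&\partial_xu+\partial_yv=0&&\text{for } x,y>0,\\
&u=v=0&&\text{for } y=0,\\
&\lim_{y\to\infty}u(t,x,y)=U(t,x).
\end{aligned}\right.
\end{equation}
Here $-G$ is the pressure gradient. The thickness of the layer is required to vanish at the leading edge $x=0$. We assume throughout that
\begin{equation}\label{stream}
U\in C^\infty\big(\R\times[0,\infty)\big),\qquad U>0,\qquad U(t+\per,x)=U(t,x),
\end{equation}
and look for $\per$-periodic solutions that are \emph{attached}, meaning that $\partial_yu>0$. They are understood as weak solutions in Crocco's variables, see Definition \ref{def}.

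Our main concern is the problem posed by \textsc{Lighthill} \cite{Lighthill}, in which
\begin{equation}\label{lighthill}
U=1+\eps g(t),\qquad \int_0^\per g(t)\dd t=0,\qquad g\not\equiv0.
\end{equation}
The pressure gradient is then adverse during part of each period. Formal theory predicts that, far from the leading edge, the steady part of the flow is the Blasius layer and the oscillatory part is a much thinner Stokes layer. Their wall shears are $\alpha/\sqrt x$, with $\alpha=0.332\ldots$, and $\eps\tau(t)$, where $\tau$ is the half-derivative of $g$. One therefore expects the flow to stay attached up to
\begin{equation}\label{prediction}
x\approx\frac{\alpha^2}{\mu^2\eps^2},\qquad \mu:=-\min\tau>0,
\end{equation}
and no further. At such distances the oscillation of the shear is as large as its mean, so the monotonicity of the Blasius profile cannot be retained by a smallness argument.

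In Theorem \ref{thmA} we show that every stream \eqref{stream} has a unique maximal attached time-periodic solution. It is defined for $0<x<X_*$, and $X_*=\infty$ if $G\geq0$. In Theorem \ref{thmB} we show that $X_*<\infty$ for every nonconstant $U=U(t)$, whatever its amplitude. The main result is Theorem \ref{thmC}, which establishes \eqref{prediction} with relative error $O(\eps)$, together with the predicted form of the flow.

The proofs rest on a comparison theorem in which $x$ is the evolution variable and $t$ is a periodic coordinate. The barriers are obtained by treating the steady and the oscillatory part separately. The oscillatory part solves a heat equation with a small drift. This drift is tuned so that the upper barrier remains valid all the way to the point where its wall shear vanishes.

After \cite{Lighthill}, the formal and numerical theory was developed by \textsc{Lin} \cite{Lin}, \textsc{Ackerberg} and \textsc{Phillips} \cite{AP} and \textsc{Pedley} \cite{Pedley}. It is also the starting point of \textsc{Goldstein}'s theory of leading-edge receptivity \cite{Goldstein}. The two-layer ansatz, and hence the prediction \eqref{prediction}, belong to this literature. The rigorous theory of monotone solutions goes back to \textsc{Oleinik}. The monograph \cite{OS} treats unsteady layers, including time-periodic ones, on short intervals in $x$; for local theory in Sobolev spaces see \cite{AWXY,MW}. Closest to the present work are the papers of \textsc{Xin} and \textsc{Zhang} \cite{XZ} and \textsc{Xin}, \textsc{Zhang} and \textsc{Zhao} \cite{XZZ}, who solve the initial-value problem globally when $G\geq0$. From them we take the use of weak solutions and $L^1$ estimates for the reciprocal shear. For adverse pressure gradients, back flow in the initial-value problem is studied in \cite{WZ}, and steady separation in \cite{DM,SWZ}. The separate treatment of the purely oscillatory part, with bounds that are uniform in a drift parameter, is a technique used for the Oseen system in \cite{GK}. We know of no earlier proof that Lighthill's problem is solvable on a length of order $\eps^{-2}$, or that \eqref{prediction} is sharp.

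\section{Notation}

Functions of period $\per$ in $t$ are regarded as functions on $\torus:=\R/\per\Z$. Subscripts $t,x,y,\eta$ denote partial derivatives. The letters $c$ and $C$ stand for positive constants that may change from line to line. We put $s_+:=\max(s,0)$ and $m(y):=\min(y,1)$. A smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$ is kept fixed.

The Blasius function $f$ is the solution to
\[
f'''+\tfrac12ff''=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1;
\]
see \cite{Weyl}. With $\alpha:=f''(0)>0$ one has $f''(Y)=\alpha\exp(-\frac12\int_0^Yf)$. In particular $f''>0$, $f''(\infty)=0$ and $f''\geq c\,(1-f')$.

\section{Preliminaries}

If $u_y>0$, one can use $\eta=u$ as an independent variable and write $u_y=w(t,x,\eta)$. For an interval $I\subset(0,\infty)$ let
\[
Q_I:=\{(t,x,\eta)\mid t\in\torus,\ x\in I,\ 0\leq\eta<U(t,x)\}.
\]
Note that $Q_I$ contains the wall $\eta=0$. We introduce
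\[
\cD:=\partial_t+\eta\,\partial_x+G\,\partial_\eta,\qquad
\cN[w]:=\cD w-w^2w_{\eta\eta},\qquad
\cB[w]:=(ww_\eta+G)|_{\eta=0}.
\]

\begin{lem}\label{crocco}
Let $\tu(t,x,y)$ be smooth and vanish at $y=0$. Assume that $\tu(t,x,\cdot)$ takes all values in $[0,U)$ and that $\tu_y>0$ as long as $\tu<U$. Define the Crocco transform $W$ of $\tu$ by $W(t,x,\tu)=\tu_y$, and put
\[
R:=\tu_t+\tu\tu_x-\tu_y\int_0^y\tu_x\dd y'-\tu_{yy}-G.
\]
Then
\begin{equation}\label{residual}
\cN[W]=\tu_y\,\partial_y\Big(\frac{R}{\tu_y}\Big),\qquad \cB[W]=-R|_{y=0}.
\end{equation}
\end{lem}

\begin{proof}
Let $L:=\partial_t+\tu\,\partial_x-(\int_0^y\tu_x)\,\partial_y-\partial_y^2$. Then $L\tu=G+R$ and $L\tu_y=R_y$. By the chain rule, $L\tu_y=\cN[W]+RW_\eta$. Since $W_\eta=\tu_{yy}/\tu_y$, the first identity follows. At $y=0$ we have $R=-\tu_{yy}-G$, which is the second.
\end{proof}

Thus \eqref{prandtl} becomes $\cN[w]=0$, $\cB[w]=0$. For a Lipschitz function $\varphi$ with compact support in $Q_I$ we put
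\[
\cE[w](\varphi):=\int_{Q_I}\frac{\cD\varphi}{w}+w_\eta\varphi_\eta .
\]
If $w$ is smooth and positive, integration by parts gives
\begin{equation}\label{parts}
\cE[w](\varphi)=\int_{Q_I}\frac{\cN[w]}{w^2}\,\varphi-\int_{\eta=0}\frac{\cB[w]}{w}\,\varphi .
\end{equation}

Let $I$ be open. We call $w$ \emph{admissible} on $I$ if $w_\eta\in L^2_{loc}(Q_I)$ and, for each compact $J\subset I$, there are constants with
\begin{equation}\label{admissible}
c\,(U-\eta)\leq w\leq C\qquad\text{a.e. in }Q_J.
\end{equation}
An admissible $w$ is a \emph{subsolution} if $\cE[w](\varphi)\leq0$ for all $\varphi\geq0$, and a \emph{supersolution} if $\cE[w](\varphi)\geq 0$ for all $\varphi\geq0$. Two further conditions will be needed:
\begin{align}
&\lim_{\sigma\to0}\ \operatorname*{ess\,sup}_{Q_J\cap\{U-\eta<\sigma\}}w=0\qquad\text{for each compact }J\subset I,\label{outer}\\
&\operatorname*{ess\,lim}_{x\to0}\ \int_\torus\int_0^U\frac{\eta\,(U-\eta)}{w}\dd\eta\dd t=0.\label{edge}
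\end{align}
The first says that the shear vanishes in the free stream. The inner integral in the second equals $\int_0^\infty u(U-u)\dd y$, so it says that the momentum thickness vanishes at the leading edge.

\begin{defn}\label{def}
An \emph{attached solution} on $(0,X)$ is an admissible function $w$ on $(0,X)$ that satisfies \eqref{outer}, \eqref{edge} and $\cE[w](\varphi)=0$ for all $\varphi$.
\end{defn}

The wall shear of an attached solution is the trace $w(t,x,0)$, and its velocity is recovered from
\begin{equation}\label{recover}
y=\int_0^{u(t,x,y)}\frac{\dd\eta}{w(t,x,\eta)}.
\end{equation}
By Lemma \ref{crocco}, every smooth time-periodic solution to \eqref{prandtl} whose shear satisfies \eqref{admissible}--\eqref{edge} defines an attached solution.

\section{A Comparison Theorem}

The results of this section hold for every stream \eqref{stream}, regardless of the sign of $G$.

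\begin{thm}\label{comparison}
Let $w_1$ be a subsolution satisfying \eqref{outer} and $w_2$ a supersolution on a bounded interval $I=(x_0,x_1)$. Assume either that $w_1\leq w_2$ for $x$ near $x_0$, or that $x_0=0$ and $w_2$ satisfies \eqref{edge}. Then $w_1\leq w_2$ a.e. in $Q_I$.
\end{thm}

\begin{proof}
Put $z_i:=1/w_i$, $d:=z_2-z_1$, $e:=w_1-w_2=w_1w_2d$ and $\mathcal J:=Gd-e_\eta$. By assumption,
\[
\int d\,(\varphi_t+\eta\varphi_x)+\mathcal J\varphi_\eta\geq0\qquad\text{for }\varphi\geq0 .
\]
For $\rho>0$ choose a smooth convex $\Phi=\Phi_\rho$ with $\Phi=0$ on $(-\infty,0]$, $\Phi'=1$ on $[\rho,\infty)$ and $\Phi''\leq2/\rho$. Mollification in $(t,x)$ commutes with $\partial_t+\eta\partial_x$. We mollify the inequality, test it with $\varphi$ times $\Phi'$ of the mollified $d$, and remove the mollification. Since $d$ is locally bounded and $d_\eta,\mathcal J\in L^2_{loc}$, this gives
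\[
\int\Phi(d)(\varphi_t+\eta\varphi_x)+\Phi'(d)\,\mathcal J\varphi_\eta+\Phi''(d)\,d_\eta\,\mathcal J\varphi\geq0.
\]
From $e_\eta=w_2^2d_\eta+(w_2^2-w_1^2)\partial_\eta z_1$ we obtain, on the support of $\varphi$,
\begin{equation}\label{flux}
d_\eta\,\mathcal J\leq C\,|d|\,|d_\eta|\,(1+|\partial_\eta z_1|).
\end{equation}
As $|d|\Phi''(d)$ is bounded by $2$ and tends to zero pointwise as $\rho\to0$, it follows that
\begin{equation}\label{kato}
\int d_+\,\cD\varphi-(e_+)_\eta\,\varphi_\eta\geq0\qquad\text{for }\varphi\geq0.
\end{equation}

Let $2\sigma_0$ be the minimum of $U$ over $\torus\times[0,x_1]$, and let $\psi:=\min(U-\eta,\sigma_0)$. We insert $\varphi=\zeta(x)(\psi-\sigma)_+$ in \eqref{kato}, where $0\leq\zeta\in C_0^\infty(I)$ and $0<\sigma<\sigma_0$. The second term contributes
\[
\iint\zeta\,\big(e_+|_{\eta=U-\sigma}-e_+|_{\eta=U-\sigma_0}\big)\dd t\dd x .
\]
By \eqref{outer} and $e_+\leq w_1$, its upper limit as $\sigma\to0$ is nonpositive. Moreover $\cD(U-\eta)=-U_x(U-\eta)$, and $\eta\geq\sigma_0$ wherever $\psi<\sigma_0$. Hence $|\cD\psi|\leq C\eta\psi$. Letting $\sigma\to0$, we find
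\[
\int_IM\,(\zeta'+C\zeta)\dd x\geq0,\qquad M(x):=\int_\torus\int_0^U\eta\,\psi\,d_+\dd\eta\dd t.
\]
Thus $\mathrm e^{-Cx}M$ is nonincreasing outside a null set. Since $d_+\leq1/w_2$, either hypothesis makes $M$ tend to zero at $x_0$. We conclude that $M=0$.
\end{proof}

Comparison gives uniqueness. It also reduces existence to the construction of barriers.

\begin{thm}\label{existence}
Let $X<\infty$. Let $W^-,W^+\in C^\infty(Q_{(0,X)})$ be admissible, satisfy \eqref{outer} and \eqref{edge}, and obey
\[
\cN[W^-]<0<\cN[W^+]\quad\text{in }Q_{(0,X)},\qquad \cB[W^-]\geq0\geq\cB[W^+].
\]
Then there is an attached solution $w$ on $(0,X)$ with $W^-\leq w\leq W^+$.
\end{thm}

\begin{proof}
By \eqref{parts} and Theorem \ref{comparison}, $W^-\leq W^+$. Put $Z^\pm:=1/W^\mp$ and, for large $n$,
\[
\Omega_n:=\{(t,x,\eta)\mid \tfrac1n<x<X-\tfrac1n,\ 0<\eta<U-\tfrac1n\}.
\]
Choose smooth functions $A,B:\R\to\R$ with $A(z)=-1/z$ and $B(z)=z$ for $\inf_{\Omega_n}Z^-\leq z\leq\sup_{\Omega_n}Z^+$, such that $\inf A'>0$ and $A',A'',B,B'$ are bounded. Let $V$ consist of the functions in $H^1(\Omega_n)$ that vanish on $\partial\Omega_n\setminus\{\eta=0\}$. For $\kappa>0$ we seek $z\in Z^++V$ with
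\begin{equation}\label{regularized}
\int_{\Omega_n}\kappa\,\nabla_{t,x}z\cdot\nabla_{t,x}\varphi+(z_t+\eta z_x)\varphi+\big(A'(z)z_\eta-GB(z)\big)\varphi_\eta=0\qquad\forall\varphi\in V.
\end{equation}
The transport term is skew-symmetric on $V$. If the arguments of $A'$ and $B$ are frozen, the Lax--Milgram lemma therefore gives a unique solution, with an $H^1$ bound independent of the frozen function. Schauder's theorem in $L^2(\Omega_n)$ then yields a solution $z=z_n$ to \eqref{regularized}.

The inequalities for $\cN[W^\pm]$ are strict on $\overline{\Omega_n}$. We can thus fix $\kappa=\kappa_n\leq1/n$ so small that, for $\varphi\geq0$, the left-hand side of \eqref{regularized} is nonnegative for $Z^+$ and nonpositive for $Z^-$. Let $d$ be $z-Z^+$ or $Z^--z$. We test the inequality for $d$ with $(X-x)\Phi'(d)\in V$, where $\Phi$ is as in the previous proof. The terms containing $\kappa$ give a nonnegative contribution, because $\int\partial_x\Phi(d)=0$. The flux in $\eta$ is estimated as in \eqref{flux}. Hence
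\[
\int_{\Omega_n}\eta\,\Phi(d)\leq C\int_{\Omega_n}\Phi''(d)\,|d|\,|d_\eta| .
\]
Letting $\rho\to0$, we obtain $Z^-\leq z_n\leq Z^+$. In particular $A'(z_n)=z_n^{-2}$ and $B(z_n)=z_n$. Testing \eqref{regularized} with $z_n$ times the square of a cut-off function now shows that $\partial_\eta z_n$ and $\sqrt{\kappa_n}\,\nabla_{t,x}z_n$ are bounded in $L^2_{loc}(Q_{(0,X)})$.

For compactness we use a standard averaging argument, cf. \cite{Bouchut}. Let $h$ be the product of $z_n$ with a fixed cut-off function supported in the interior of $Q_{(0,X)}$. Then
\[
(\partial_t+\eta\partial_x-\kappa_n\Delta_{t,x})h=H_0+\partial_\eta H_1,
\]
where $h$, $h_\eta$ and $H=(H_0,H_1)$ are bounded in $L^2$ and have a common compact support. We take the Fourier transform in $(t,x)$, with dual variables $(\omega,\xi)$, and put $N:=|(\omega,\xi)|$. For $\rho\leq1$, the values of $\eta$ in the support with $|\omega+\eta\xi|\leq2\rho N$ have measure at most $C\rho$. The multiplier
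\[
\frac{1-\chi\big(|\omega+\eta\xi|/(\rho N)\big)}{i(\omega+\eta\xi)+\kappa_nN^2}
\]
and its $\eta$-derivative are bounded by $C\rho^{-2}N^{-1}$. We multiply the equation by this function and by the complex conjugate of $\hat h$, and integrate in $\eta$. With norms taken in $\eta$, the result is
\[
\|\hat h\|_2^2\leq C\rho\,\|\hat h\|_{H^1}^2+C\rho^{-2}N^{-1}\|\hat h\|_{H^1}\|\hat H\|_2 .
\]
The choice $\rho=N^{-1/3}$ for $N\geq1$ shows that $h$ is bounded in $H^{1/6}$.

Consequently a subsequence of $z_n$ converges a.e. to some $z$ with $Z^-\leq z\leq Z^+$, and $\partial_\eta z_n$ converges weakly in $L^2_{loc}$. Passing to the limit in \eqref{regularized}, we get $\cE[1/z]=0$. The function $w:=1/z$ inherits \eqref{admissible}--\eqref{edge} from $W^\pm$.
\end{proof}

\section{The Oscillatory Problem}

Let $g\in C^\infty(\torus)$ be real, nonzero and of mean zero, with Fourier coefficients $g_n$. Let $\gamma_n$ be the square root of $2\pi in/\per$ with positive real part. The Stokes layer is $g-S$, where
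\begin{equation}\label{stokes}
S(t,y):=\sum_{n\neq0}g_n\,\mathrm e^{2\pi int/\per-\gamma_ny}.\qquad\text{We put}\qquad \tau(t):=-S_y(t,0),\quad\mu:=-\min\tau .
\end{equation}
Since $\tau$ is nonzero and has mean zero, $\mu>0$. We need a version of $S$ with a drift. For $\ell\geq1$ let $k(y):=y\,\chi(y/\ell)$, and consider
\begin{equation}\label{drift}
S^\beta_t-S^\beta_{yy}=\beta\,k(y)\,S^\beta_y\quad\text{in }\torus\times(0,\infty),\qquad S^\beta(t,0)=g(t).
\end{equation}

\begin{thm}\label{linear}
There are $c_0,c_1>0$, depending only on $\per$, with the following property. For each $\ell\geq1$ there is $\beta_0>0$ such that \eqref{drift} has a solution of time-mean zero for $|\beta|\leq\beta_0$. It is smooth in $(\beta,t,y)$, and $S^0=S$. Each of its derivatives, including those in $\beta$, is bounded by $C(\ell)\,\mathrm e^{-c_0y}$. Moreover,
\begin{equation}\label{hopf}
\sigma-S_y^\beta(t,y)\geq c_1\,\sigma\,m(y)\qquad\text{whenever}\qquad\sigma\geq\mu_\beta:=\max_tS^\beta_y(t,0),
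\end{equation}
and $\mu_\beta\geq\mu/2$.
\end{thm}

\begin{proof}
For $n\neq0$ the Fourier coefficient $S_n$ of $S^\beta$ is to solve
\[
S_n(y)=g_n\mathrm e^{-\gamma_ny}+\beta\int_0^\infty\frac{\mathrm e^{-\gamma_n|y-y'|}-\mathrm e^{-\gamma_n(y+y')}}{2\gamma_n}\,k(y')\,S_n'(y')\dd y'.
\]
Put $c_0:=\frac12\operatorname{Re}\gamma_1$. In the norm $\sup \mathrm e^{c_0y}(|S_n|+|S_n'|)$, the integral operator is bounded by $C\ell$, uniformly in $n\neq0$. For small complex $\beta$, a Neumann series thus yields a solution that is holomorphic in $\beta$ and has norm at most $C|n|\,|g_n|$. Derivatives in $\beta$ are estimated by Cauchy's formula, and higher derivatives in $y$ by the differential equation, at the cost of powers of $|n|$. As $g_n$ decays rapidly, summation gives the asserted bounds. They imply $\mu_\beta=\mu+O(\beta)$.

To prove \eqref{hopf}, let
\[
H(t,y):=\int_0^\infty\frac{y\,\mathrm e^{-y^2/4s}}{\sqrt{4\pi}\,s^{3/2}}\,\big(\sigma-S^\beta_y(t-s,0)\big)\dd s .
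\]
The last factor is nonnegative and has mean $\sigma$. For $s\geq\max(\per,y^2)$ the kernel is at least $c\,ys^{-3/2}$. Summing over periods, we get $H\geq2c_1\sigma\,m(y)$. If $\beta=0$, then $H=\sigma-S_y$. In general, the difference $\sigma-S_y^\beta-H$ vanishes at $y=0$. By its Fourier series, it is bounded by $C(\ell)|\beta|$ together with its $y$-derivative. It is therefore at most $C(\ell)|\beta|\,m(y)$ in modulus. Since $\sigma\geq\mu/2$, \eqref{hopf} follows for small $\beta_0$.
\end{proof}

After decreasing $\beta_0$, we may further assume that
\begin{equation}\label{uniform}
|S^\beta|+|S^\beta_y|+|S^\beta_{yy}|\leq C\,\mathrm e^{-c_0y}\qquad\text{with $C$ independent of $\ell$.}
\end{equation}

\section{The Nonlinear Problem}

We begin with general streams.

\begin{thm}\label{thmA}
Let $U$ satisfy \eqref{stream}. There are $X_*\in(0,\infty]$ and an attached solution $w$ on $(0,X_*)$ such that every attached solution is a restriction of $w$. If $G\geq0$, then $X_*=\infty$.
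\end{thm}

\begin{proof}
By Theorem \ref{comparison}, two attached solutions agree where both are defined. It remains to find barriers for Theorem \ref{existence} on some interval $(0,X)$, and on every bounded one if $G\geq0$. Put $r:=\eta/U$. Then $\cD r=(1-r)\big(U_t/U+(1+r)U_x\big)$, so that $|\cD r|\leq C(1-r)$ for $x\leq X$. For $W=a(x)h(r)$ we have
\[
\frac{\cN[W]}{W}=\eta\,\frac{a'}{a}+\frac{h'}{h}\,\cD r-\frac{a^2}{U^2}\,hh'',\qquad\cB[W]=\frac{a^2}{U}\,h(0)h'(0)+G.
\]
For $W^+$ take $h=\sqrt{1-r}$ and $a=K/\sqrt x$. Since $-hh''\geq\frac14$ and $h'(0)<0$, both inequalities hold when $K$ is large.

For $W^-$ take $a=\kappa\,\mathrm e^{-\Lambda x}/\sqrt x$. Let $h$ be smooth and positive on $[0,1)$, with $h=1-r$ near $r=1$ and $h''>0$ on some interval $[0,r_0]$. Considering $r\leq r_0$ and $r\geq r_0$ separately, we see that for small $\kappa$
\[
-\frac{\eta}{2x}-\frac{a^2}{U^2}\,hh''\leq-\frac{c}{x},\qquad c=c(\kappa,\Lambda,X)>0.
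\]
In the general case we choose $\Lambda=0$ and $h'(0)>0$. Then $\cN[W^-]<0\leq\cB[W^-]$ for small $x$. If $G\geq0$, we choose $h'(0)=0$ instead. Then $\cB[W^-]=G\geq0$ and $|h'\cD r|\leq C\eta h$, so $\Lambda=C$ gives $\cN[W^-]<0$ on all of $(0,X)$. Conditions \eqref{admissible}--\eqref{edge} are evident for both barriers.
\end{proof}

A stream that depends only on time satisfies $G\geq0$ only if it is constant. In all other cases the layer cannot stay attached.

\begin{thm}\label{thmB}
If $U=U(t)$ is not constant, then $X_*<\infty$.
\end{thm}

\begin{proof}
Assume $X_*=\infty$. Let $g$ be $U$ minus its mean. Fix $\ell$ with $c_1\mu(\ell-1)>4\max U$, and then $\beta\in(0,\beta_0]$ with $\beta\ell^2\leq c_1$. For $0\leq y\leq\ell$ put
\[
\tu:=\sigma(x)\,h(y)+g(t)-S^\beta(t,y),\qquad h(y):=\int_0^y\mathrm e^{-\beta s^2/2}\dd s,\qquad\sigma(x):=\sigma_0-\rho\,(x-1),
\]
where $0<\rho\leq1$. We choose $\sigma_0>\mu_\beta+1$ so large that, for $1\leq x\leq2$, the function $\tu_y$ exceeds the supremum of $w$ over $Q_{[1,2]}$. Let $x_1$ be defined by $\sigma(x_1)=\mu_\beta$.

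For $1<x<x_1$ the wall shear of $\tu$ is positive, and \eqref{hopf} gives
\[
\tu_y\geq c_1\sigma m-\tfrac12\sigma\beta y^2\geq\tfrac14c_1\mu\,m .
\]
In particular $\tu>U$ at $y=\ell$. The Crocco transform $W$ of $\tu$ is therefore defined and admissible on $(1,x_1)$. By \eqref{drift},
\[
R=\beta y\,\tu_y-\rho\Big(\tu h-\tu_y\int_0^yh\Big),\qquad
\partial_y\Big(\frac R{\tu_y}\Big)=\beta-\rho\Big(\frac{\tu h'}{\tu_y}-\frac{\tu\,h\,\tu_{yy}}{\tu_y^2}\Big).
\]
Since $|\tu|+h\leq Cy$, the last bracket is bounded independently of $\rho$. Also $R=0$ at the wall. For small $\rho$, Lemma \ref{crocco} thus shows that $W$ is a supersolution, and Theorem \ref{comparison} yields $w\leq W$ on $(1,x_1)$. But $\min_tW(t,x,0)\to0$ as $x\to x_1$. This contradicts the lower bound \eqref{admissible} for $w$ on $[1,x_1]$.
\end{proof}

We now determine $X_*$ in Lighthill's problem.

\begin{thm}\label{thmC}
Let $U$ be given by \eqref{lighthill} with $g\in C^\infty(\torus)$, and let $S,\tau,\mu$ be as in \eqref{stokes}. There are $\eps_0,C>0$, depending only on $g$ and $\per$, such that for $0<\eps\leq\eps_0$
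\begin{equation}\label{length}
\Big|X_*-\frac{\alpha^2}{\mu^2\eps^2}\Big|\leq\frac C\eps .
\end{equation}
Moreover, for a.e. $(t,x)$ with $0<x<\alpha^2\mu^{-2}\eps^{-2}-C/\eps$, and all $y\geq0$,
\begin{align}
\Big|w(t,x,0)-\frac\alpha{\sqrt x}-\eps\,\tau(t)\Big|&\leq\frac{C\eps}{\sqrt x},\label{shear}\\
\Big|u(t,x,y)-f'\Big(\frac y{\sqrt x}\Big)-\eps\big(g(t)-S(t,y)\big)\Big|&\leq\frac{C\eps\,y}{\sqrt x}.\label{profile}
\end{align}
\end{thm}

Two lemmas provide the barriers. The first concerns their steady part. We write $Y:=y/\sqrt x$. For a profile $F$ with $F(0)=0$ and $F'>0$, the steady field $\bar u:=F(Y)$ has normal velocity $\bar v=(YF-\int_0^YF)/(2\sqrt x)$, and
\begin{equation}\label{steadyres}
\bar u\bar u_x+\bar v\bar u_y-\bar u_{yy}=\frac{b(Y)}{\sqrt x}\,\bar u_y,\qquad b:=-\frac{F''}{F'}-\frac12\int_0^YF .
\end{equation}

\begin{lem}\label{steady}
There is $\kappa>0$ such that, for all small $\delta\neq0$, the profile
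\[
F(Y):=f'\big(\sqrt{1+\delta}\;Y\big)-\kappa\,\delta\,Y^3\chi(Y)
\]
satisfies $F'>0$ and $F''(0)=b(0)=0$. Furthermore, $c\leq b'/\delta\leq C$ on $[0,\infty)$, and $F'\geq c$ and $|b''|\leq C|\delta|$ on $[0,2]$.
\end{lem}

\begin{proof}
If $\kappa=0$, the Blasius equation gives $b'=\frac\delta2f'(\sqrt{1+\delta}\,Y)$. For $Y\geq2$ this formula holds for every $\kappa$. On $[0,2]$ the function $b$ depends smoothly on $(Y,\delta,\kappa\delta)$ and vanishes for $\delta=0$. Hence
\[
b'=\delta\big(\tfrac12f'+\kappa j\big)+O(\delta^2),
\]
where $j$ is smooth, does not depend on $\kappa$, and $j(0)=6/\alpha$. Since $f'>0$ for $Y>0$, the bracket is positive on $[0,2]$ when $\kappa$ is small. The other assertions are immediate.
\end{proof}

Next we add an oscillatory part. With $F$ and $b$ as above, let
\begin{equation}\label{barrier}
\tu:=F(Y)+\eps q,\qquad q:=g(t)-\chi(Y)\,S^{\beta(x)}(t,y),\qquad\beta(x):=\frac{b'(0)\,(1-\chi(x))}{x}.
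\end{equation}
Then $\tu=0$ at $y=0$ and $\tu\to U$ as $y\to\infty$. For $x\geq2$, the drift $\beta y$ is exactly the linear part of $b(Y)/\sqrt x$ at the wall.

\begin{lem}\label{barriers}
One can fix $\ell\geq1$ and $K>0$ such that the following holds for $\delta=\pm K\eps$ and all small $\eps$. The wall shear of $\tu$ satisfies
\begin{equation}\label{barriershear}
\tu_y(t,x,0)=\frac{\alpha}{\sqrt x}+\eps\,\tau(t)+O\Big(\frac\eps{\sqrt x}\Big)\qquad\text{for all }x>0.
\end{equation}
Let $X_\pm$ be the first $x$ at which its minimum over $t$ vanishes. On $(0,X_\pm)$ one has $\tu_y>0$. There, the Crocco transform $W^\pm$ satisfies \eqref{admissible}--\eqref{edge}, $\pm\cN[W^\pm]>0$ and $\cB[W^\pm]=0$.
\end{lem}

\begin{proof}
We shall choose first $\ell$, then $K$, and finally the upper bound on $\eps$. Hence $\delta$ and $\beta$ may be assumed as small as needed. At the wall,
\[
\tu_y=\alpha\sqrt{1+\delta}\,/\sqrt x-\eps\,S^{\beta}_y(t,0).
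\]
Since $|\beta|\leq C|\delta|/(1+x)$, Theorem \ref{linear} gives \eqref{barriershear}. From now on let $x<X_\pm$. Then $\eps\sqrt x\,\mu_\beta<\alpha\sqrt{1+\delta}$, and in particular
\begin{equation}\label{range}
\eps\sqrt x\leq4\alpha/\mu .
\end{equation}

We first bound $\Theta:=\sqrt x\,\tu_y$. For $Y\geq2$ we have $\Theta=F'>0$. We claim that
\begin{equation}\label{theta}
\Theta\geq c\,m(y)\quad\text{and}\quad|\Theta_y|\leq\frac C{1+y}\qquad\text{for }Y\leq2,\ x\geq x_1,
\end{equation}
with $x_1\geq2$, $c$ and $C$ independent of $\ell$ and $K$. By \eqref{uniform} and \eqref{range}, $\Theta-F'(Y)$ and its $y$-derivative are $O(\mathrm e^{-c_0y})$. This gives the second inequality, and also the first one for $y\geq y_1$, where $y_1$ is a large constant. If $y\leq y_1$ and $x\geq y_1^2$, then
\[
\Theta=F'(Y)-F'(0)+\eps\sqrt x\,(\sigma-S^\beta_y),\qquad\sigma:=\frac{F'(0)}{\eps\sqrt x}>\mu_\beta .
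\]
So \eqref{hopf} yields $\Theta\geq c_1F'(0)\,m-Cy^2/x$, and \eqref{theta} follows for large $x_1$. For $x\leq x_1$ and $Y\leq2$ we simply have $\Theta=F'+O(\eps)\geq c$.

Thus $\tu_y>0$, and $W^\pm$ is smooth and positive on $Q_{(0,X_\pm)}$. For $Y\geq2$ we have $U-\tu=1-f'(\sqrt{1+\delta}\,Y)$. The properties of $f$ now imply \eqref{admissible} and \eqref{outer}. They also give $\int_0^\infty(U-\tu)\dd y\leq C\sqrt x$, and hence \eqref{edge}.

We turn to the residual. With $p:=-\int_0^yq_x\dd y'$, identity \eqref{steadyres} gives
\begin{equation}\label{split}
\begin{aligned}
R&=\Big(\frac{b(Y)}{\sqrt x}+\eps p\Big)\tu_y+\eps E,\\
E&:=q_t-g'-q_{yy}+\Big(\bar v-\frac{b(Y)}{\sqrt x}\Big)q_y+q\,\bar u_x+\tu\,q_x .
\end{aligned}
\end{equation}
By \eqref{drift} and $k(0)=0$, we have $R=0$ at the wall. Hence $\cB[W^\pm]=0$. Clearly $|p_y|=|q_x|\leq C(\ell)/x$. We shall show that
\begin{equation}\label{error}
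\eps\,\Big|\partial_y\Big(\frac E{\tu_y}\Big)\Big|\leq\frac{C(\ell)\,\eps+C\,\mathrm e^{-c_0\ell/2}\,|\delta|}{x},
\end{equation}
where $C$ is independent of $\ell$ and neither constant depends on $K$. We distinguish three regions.

If $Y\geq2$, then $q=g$ and $E/\tu_y=-g\,y/(2x)$, so \eqref{error} holds.

If $Y\leq2$ and $x\leq x_1$, then $|E|+\sqrt x\,|E_y|\leq C(\ell)/x$, while $\tu_y\geq c/\sqrt x$ and $|\tu_{yy}|\leq C/x$. Again \eqref{error} follows.

Finally let $Y\leq2$ and $x\geq x_1$. Here $\tu_y$ may be arbitrarily small at the wall, so $E$ must be shown to vanish there to second order. By \eqref{drift},
\[
E=\Big(\frac{b(Y)}{\sqrt x}-\beta y-\bar v\Big)S^\beta_y+\beta\,(y-k)\,S^\beta_y+q\,\bar u_x+\tu\,q_x+E_0 .
\]
The remainder $E_0$ comes from $\chi(Y)$. It vanishes for $Y\leq1$ and is $O(\mathrm e^{-c_0\sqrt x/2})$ together with its $y$-derivative. By the choice of $\beta$, the first bracket is $O(y^2x^{-3/2})$ and its $y$-derivative is $O(yx^{-3/2})$. The second term vanishes for $y\leq\ell$ and is estimated by \eqref{uniform}. For the third and fourth terms we use
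\begin{align*}
&|q|\leq Cm,\qquad|q_y|\leq C\mathrm e^{-c_0y},\qquad|\bar u_x|+y\,|\bar u_{xy}|\leq Cy\,x^{-3/2},\\
&|\tu|+y\,|\tu_y|\leq Cy\,x^{-1/2},\qquad|q_x|+m\,|q_{xy}|\leq C(\ell)\,x^{-2}\,m\,\mathrm e^{-c_0y/2}.
\end{align*}
The last bound holds because $|\beta'|\leq Cx^{-2}$ and $\partial_\beta S^\beta$ vanishes at the wall. Altogether,
\[
|E_y|\leq\Gamma\,m(y),\qquad\Gamma:=C(\ell)\,x^{-3/2}+C\,\mathrm e^{-c_0\ell/2}\,|\delta|\,x^{-1}.
\]
Since $E=0$ at the wall, also $|E|\leq\Gamma\,y\,m(y)$. Using \eqref{theta} and $y\leq(1+y)\,m(y)$, we deduce
\[
\eps\,\Big|\partial_y\Big(\frac E{\tu_y}\Big)\Big|\leq\eps\sqrt x\,\Big(\frac{|E_y|}\Theta+\frac{|E|\,|\Theta_y|}{\Theta^2}\Big)\leq C\,\eps\sqrt x\;\Gamma .
\]
In view of \eqref{range}, this proves \eqref{error}.

Combining \eqref{split}, \eqref{error} and Lemma \ref{steady}, we arrive at
\[
\pm x\,\partial_y\Big(\frac R{\tu_y}\Big)\geq\big(c-C\mathrm e^{-c_0\ell/2}\big)K\eps-C(\ell)\,\eps .
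\]
For large $\ell$, and subsequently large $K$, the right-hand side is positive. By continuity the inequality extends to the wall. Lemma \ref{crocco} now gives $\pm\cN[W^\pm]>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Evaluating \eqref{barriershear} at $x=X_\pm$, we find $\eps\mu\sqrt{X_\pm}=\alpha+O(\eps)$. Therefore
\[
X_\pm=\frac{\alpha^2}{\mu^2\eps^2}+O\Big(\frac1\eps\Big).
\]
Put $X:=\min(X_-,X_+)$. By Lemma \ref{barriers} and Theorem \ref{existence}, we have $X_*\geq X$ and $W^-\leq w\leq W^+$ on $(0,X)$.

Suppose that $X_*>X_+$. Theorem \ref{comparison} then gives $w\leq W^+$ on $(0,X_+)$. As $\min_tW^+(t,x,0)\to0$ for $x\to X_+$, this contradicts \eqref{admissible} on a compact neighborhood of $X_+$. Hence $X\leq X_*\leq X_+$, which proves \eqref{length}.

Taking traces at $\eta=0$ in $W^-\leq w\leq W^+$ and using \eqref{barriershear}, we obtain \eqref{shear}. By \eqref{recover}, the same inequalities place $u$ between the two fields \eqref{barrier} with $\delta=\pm K\eps$. For both of them $|F-f'|\leq C\eps Y$ and $|\chi(Y)S^\beta-S|\leq CY$. This yields \eqref{profile} and completes the proof.
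\end{proof}

\begin{rem}
For $g(t)=\cos\omega t$ one has $\tau(t)=\sqrt\omega\cos(\omega t+\pi/4)$. When $x$ is large, the error in \eqref{shear} is small compared with $\eps\tau$. So \eqref{shear} confirms the phase lead of $\pi/4$ of the skin friction found in \cite{Lighthill}, and \eqref{length} reads $\omega X_*=\alpha^2\eps^{-2}+O(\eps^{-1})$ with $\alpha^2\approx0.110$.

The upper barrier also shows that, within a distance $O(1/\eps)$ of $X_*$, the least wall shear over a period is $O(\eps^2)$, whereas the Blasius shear there is of order $\eps$. We have not proved that it tends to zero exactly at $X_*$. Nor have we examined the higher regularity of $w$. Whether a time-periodic solution with back flow exists beyond $X_*$ remains open.
\end{rem}

\end{document}
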